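\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Smooth rigidity of non-hyperbolic maximal entropy measures]{Smooth rigidity of non-hyperbolic maximal entropy measures in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the known dichotomies for partially hyperbolic skew products and discretized Anosov flows, a non-hyperbolic measure of maximal entropy forces the diffeomorphism to commute with a continuous flow along its center leaves. We classify, up to smooth conjugacy, the transitive accessible $C^\infty$ diffeomorphisms of $3$-manifolds that have such a flow. No invariant volume is assumed. Either the flow is $C^\infty$, or the map is obtained from an algebraic contact model by sliding points along one strong foliation. The second family contains examples whose flow is not $C^1$. In dimension three this answers a question of Crovisier and Poletti and identifies all the counterexamples.
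\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a diffeomorphism of a closed manifold $M$. A measure of maximal entropy (m.m.e.) is an invariant probability whose entropy equals the topological entropy of $f$. If $f$ is partially hyperbolic with one-dimensional center, such measures exist, and an ergodic one is hyperbolic exactly when its center Lyapunov exponent is not zero. Much of the theory depends on whether this exponent vanishes. Which diffeomorphisms have a non-hyperbolic m.m.e.?

The known answers are topological. For accessible systems on $3$-manifolds with compact center leaves, F.~Rodriguez Hertz, M.~A.~Rodriguez Hertz, Tahzibi and Ures \cite{HHTU} showed that a non-hyperbolic m.m.e.\ makes $f$, up to finite lifts and iterates, topologically conjugate to a rotation extension of an Anosov map. Ures, Viana and Yang \cite{UVY} sharpened their dichotomy on nilmanifolds. Tahzibi and Cubas \cite{TC} replaced accessibility by the assumption that $M$ is the unique invariant minimal $u$-saturated set. For discretized Anosov flows with minimal strong foliations, the dichotomy of Buzzi, Fisher and Tahzibi \cite{BFT} was completed by Crovisier and Poletti \cite{CP}: in the accessible non-hyperbolic case, $f$ is the time-one map of a topological Anosov flow. They asked whether this flow is smooth \cite[Question 3]{CP}. They pointed out that the difficulty is transverse to the flow, where the known arguments need an invariant volume, and they expected counterexamples.

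In this paper we give the smooth classification in dimension three. From now on $M$ is a closed connected $3$-manifold, $f$ is a $C^\infty$ partially hyperbolic diffeomorphism with splitting $TM=E^s\oplus E^c\oplus E^u$ into line bundles, and smooth means $C^\infty$.

\begin{definition}
A \emph{center flow} of a dynamically coherent $f$ is a continuous flow $(\varphi_t)$ that commutes with $f$ and whose orbits are the center leaves.
\end{definition}

We call $f_0$ a \emph{contact model} if it is partially hyperbolic, its three bundles are smooth, and it preserves a smooth contact form with kernel $E^s\oplus E^u$. These maps are algebraic. By a theorem of Mion-Mouton \cite{MM}, which extends work of Ghys \cite{Gh}, either $f_0$ is finitely covered by an affine automorphism of a Heisenberg nilmanifold, or an iterate of $f_0$ is smoothly conjugate to a time-$t$ map of an algebraic contact Anosov flow on a quotient of $\widetilde{\mathrm{SL}}_2(\R)$.

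\begin{definition}
A \emph{stable slide} of a contact model $f_0$ is a smooth diffeomorphism $g$ such that
\begin{itemize}
\item[(a)] $g(z)$ lies on the $f_0$-stable leaf of $f_0(z)$, at a distance along the leaf that is bounded independently of $z$;
\item[(b)] $Dg$ uniformly contracts the stable bundle of $f_0$.
\end{itemize}
An \emph{unstable slide} of $f_0$ is the inverse of a stable slide of $f_0^{-1}$.
\end{definition}

\begin{theorem}\label{main}
Let $f$ be transitive and accessible, with a center flow $(\varphi_t)$. Then at least one of the following occurs.
\begin{itemize}
\item[(1)] The flow $(\varphi_t)$ is smooth. In this case either it is a circle action, or it is an Anosov flow and $f^k=\varphi_T$ for some $k\geq1$ and $T\neq0$.
\item[(2)] The map $f$ is smoothly conjugate to a stable or unstable slide of a contact model.
\end{itemize}
In particular, one of the bundles $E^s$, $E^c$, $E^u$ is smooth.

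Conversely, every slide of a contact model is partially hyperbolic, transitive and accessible, and has a center flow. There are slides with no $C^1$ center flow arbitrarily $C^\infty$-close to a Heisenberg automorphism, and also arbitrarily $C^\infty$-close to the time-one map of the geodesic flow of some hyperbolic surface.
\end{theorem}

The closest earlier results are of two kinds. Bonatti and Zhang \cite{BZ} proved that a transitive $f$ with topologically neutral center has a center flow, provided it preserves an orientation of $E^c$. They classified these maps up to topological conjugacy, and Theorem \ref{main} is the smooth classification of the accessible ones. For volume preserving maps, Avila, Viana and Wilkinson \cite{AVW1,AVW2} obtained smooth center flows from the disintegration of volume along the center. Their method does not apply here, and alternative (2) shows that the conclusion itself changes. The smooth classifications in \cite{CPH,MM} assume that the invariant bundles are smooth. A map with a center flow that is not accessible has jointly integrable strong bundles (Lemma \ref{access}), and we make no smoothness claim in that case.

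The proof studies the temporal distance, that is, the time needed to close a small $su$-quadrilateral along the center. Every $\varphi_t$ preserves it, and we show that it determines the smooth structure of the strong leaves, with only the stated exceptions. The expansion that we use is a first-order version of the templates of Tsujii and Zhang \cite{TZ}. The idea of recovering smooth invariants from such expansions appears in the work of Gogolev, Leguil and Rodriguez Hertz \cite{GLR} on conjugacies between smooth dissipative Anosov flows. There, regular strong bundles and an exchange of the two SRB measures remain as exceptional cases. Here there is no smooth flow to start from, and $f$ may have no periodic points. We compare five of the maps $\varphi_t$ at once to get smoothness along one strong foliation. High order finite differences then show that either the flow is also smooth along the other strong foliation, or that foliation is itself smooth. In the latter case we build the contact model.

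We now state the consequences for measures of maximal entropy. We say that $f$ is a \emph{skew product over Anosov} if it is dynamically coherent, its center leaves are the fibers of a topological circle bundle over $\T^2$, the quotient map is conjugate to an Anosov automorphism, and $f$ preserves orientations of the three bundles. Every dynamically coherent $f$ with compact center leaves has this form after a finite lift and an iterate \cite{HHTU}.

\begin{corollary}\label{skew}
Let $f$ be a skew product over Anosov. Assume that $f$ is accessible, or that $M$ is the unique invariant minimal $u$-saturated set. Then at least one of the following occurs:
\begin{itemize}
\item[(1)] every ergodic m.m.e.\ is hyperbolic;
\item[(2)] $E^s$ and $E^u$ are jointly integrable;
\item[(3)] $f$ commutes with a free smooth circle action along the center leaves;
\item[(4)] $f$ is smoothly conjugate to a slide of a contact model of Heisenberg type.
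\end{itemize}
In particular, an accessible skew product on $\T^3$ has a non-hyperbolic ergodic m.m.e.\ if and only if it is smoothly conjugate to a map
$$(x,\theta)\mapsto(g(x),\theta+\psi(x)),$$
where $g$ is a smooth Anosov diffeomorphism of $\T^2$ and $\psi:\T^2\to\R/\mathbb Z$ is smooth.
\end{corollary}

\begin{corollary}\label{flows}
Let $f$ be an accessible discretized Anosov flow with minimal strong foliations and a non-hyperbolic ergodic m.m.e. Then $f$ is the time-one map of a smooth Anosov flow, or it is smoothly conjugate to a slide of a contact model. Some maps of the second kind are not the time-one map of any $C^1$ center flow.
\end{corollary}

\section{Partial hyperbolicity and center flows}

\subsection{General definitions and standard facts}
We write $\F^*$, $*\in\{s,c,u,cs,cu\}$, for the invariant foliations. A set is $*$-saturated if it is a union of leaves of $\F^*$. The map $f$ is accessible if any two points are joined by a path made of finitely many stable and unstable arcs. We use an adapted Riemannian metric. A family of objects is \emph{uniformly smooth} if its derivatives of each order are bounded independently of the base point. Constants in $O(\cdot)$ and $\asymp$ are independent of the base point.

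If $f$ is dynamically coherent, two nearby points $z,z'$ are joined by a unique short path with one center, one stable and one unstable leg, in any prescribed order. The legs have length $O(d(z,z'))$. We call this the local product structure. We also use the following facts.

\begin{itemize}
\item[(F1)] The invariant bundles are H\"older. Local strong leaves are uniformly smooth and depend H\"older continuously on the base point in the $C^0$ topology \cite{HPS,PSW}. By interpolation, the same holds in each $C^r$ topology.
\item[(F2)] Let $f$ be dynamically coherent. Since $\dim E^c=1$, the local strong holonomy between the center leaves of two points $z,z'$ of a strong plaque is $C^1$. The logarithm of its derivative at $z$ is $O(d(z,z')^\kappa)$ for some $\kappa>0$. If $Df$ also preserves a continuous norm on $E^c$, then $f$ is $r$-bunched for every $r$. In that case the leaves of $\F^c,\F^{cs},\F^{cu}$ are uniformly smooth, and so are the foliations $\F^s$ inside $cs$-leaves and $\F^u$ inside $cu$-leaves \cite{HPS,PSW,W}.
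\item[(F3)] Given two transverse continuous foliations with uniformly smooth leaves, a function that is uniformly smooth along both is smooth, with uniform bounds \cite{J}.
\item[(F4)] Let $S$ be a locally compact subset of a manifold. Suppose that for any $a,b\in S$ some local $C^r$ diffeomorphism sends $a$ to $b$ and the germ of $S$ at $a$ to the germ of $S$ at $b$. Then $S$ is a $C^r$ submanifold \cite[Theorem B]{W}.
\item[(F5)] Let $\nabla_\rho g(x)=g(x+\rho)-g(x)$, and let $0<r<K$ with $r$ not an integer. A uniformly bounded family of continuous functions on an interval that satisfies $|\nabla^K_\rho g|\leq C\rho^r$ is uniformly $C^r$ on compact subintervals \cite[Chapter 2]{DL}.
\end{itemize}

\subsection{Minimal sets and regularity along the center}
Until the end of Section \ref{sec:model}, $f$ has a center flow $(\varphi_t)$. The three lemmas below follow familiar arguments; compare \cite{BZ,AVW2,CP}.

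\begin{lemma}\label{asymp}
We have $\F^s(z)=\{z':d(f^nz,f^nz')\to0\text{ as }n\to+\infty\}$, and similarly for $\F^u$. Consequently each $\varphi_t$ preserves $\F^s$ and $\F^u$.
\end{lemma}

\begin{proof}
Let $z,z'$ be forward asymptotic. For large $n$, join $f^nz$ to $f^nz'$ by a short path with three legs. By uniqueness, $f$ maps each of these paths to the next, and their lengths tend to zero. The unstable leg is expanded, so it is trivial. The center leg has constant duration for a flow without fixed points, so it is trivial too. The last assertion follows because $\varphi_t$ is uniformly continuous and commutes with $f$.
\end{proof}

\begin{lemma}\label{minimal}
If $f$ is transitive, every nonempty closed invariant $u$-saturated set equals $M$. The same holds for $s$-saturated sets.
\end{lemma}

\begin{proof}
Let $K$ be minimal among these $u$-saturated sets. The sets $K_t=\varphi_tK$ are also minimal, so any two are equal or disjoint. The set $Z=\{t:K_t=K\}$ is a closed subgroup of $\R$.

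Take $z\in K$ and $t'\geq t+1$ with $\varphi_tz$ and $\varphi_{t'}z$ very close. Then $\F^u(\varphi_{t'}z)$ meets $\F^s(\varphi_{t+\tau}z)$ for some $|\tau|<1$. The compact invariant sets $K_{t'}$ and $K_{t+\tau}$ contain forward asymptotic points, so they intersect. Hence $Z\neq\{0\}$.

It follows that $\Lambda=\bigcup_tK_t$ is compact, invariant and $cu$-saturated. Its local stable manifolds cover a neighborhood of $\Lambda$, and this neighborhood contains a point with dense forward orbit. Hence $\Lambda=M$. If $Z\neq\R$, sending $K_t$ to $t\bmod Z$ defines a nonconstant continuous invariant function, which contradicts transitivity. So $Z=\R$ and $K=M$.
\end{proof}

\begin{lemma}\label{center}
If $f$ is accessible, then $X=\partial_t\varphi_t|_{t=0}$ exists and is a nowhere vanishing, H\"older, $Df$-invariant vector field. The curves $t\mapsto\varphi_tz$ are uniformly smooth.
\end{lemma}

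\begin{proof}
Let $\ell_z(t)$ be the signed length of the orbit from $z$ to $\varphi_tz$. It is an increasing function. If $z,z'$ lie on one strong leaf, Lemma \ref{asymp} gives $\ell_{z'}=h\circ\ell_z$ near $0$, where $h$ is the $C^1$ holonomy between the center leaves.

By Lebesgue's theorem, $v(z)=\ell_z'(0)$ exists at some point. By accessibility it exists everywhere. If it vanished somewhere it would vanish everywhere, and $\ell_z$ would be constant. So $v>0$. A derivative has a point of continuity, so $v$ is continuous along the center at some point, and hence at every point. By (F2), $\log v$ is uniformly H\"older along strong leaves. Thus $X$ is continuous. It is $Df$-invariant, so the second part of (F2) applies.

An $su$-path from $\varphi_{t_1}z$ to $\varphi_{t_2}z$ now gives a smooth local diffeomorphism $(t,\ell)\mapsto(t+t_2-t_1,h(\ell))$ that preserves the graph of $\ell_z$. By (F4) this graph is smooth. Since $\ell_z$ is $C^1$, it is a smooth function. The bounds are uniform, because every short center arc is the image, under two local strong holonomies, of a subarc of one of finitely many fixed center arcs. Finally, $v$ is H\"older along the three foliations, and hence on $M$.
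\end{proof}

In the accessible case, let $\alpha$ be the H\"older $1$-form with kernel $E^s\oplus E^u$ and $\alpha(X)=1$. It is $f$-invariant. On $\F^{cu}_\loc(z)$ it is the differential of the function $\Theta_z$ that equals $\tau$ on $\F^u_\loc(\varphi_\tau z)$. This function is uniformly smooth by (F2) and Lemma \ref{center}. The same holds on $\F^{cs}_\loc(z)$.

\subsection{Normal forms}
Choose a unit vector in each line $E^u(z)$ and $E^s(z)$. When we compare nearby points or take limits, we make these choices continuously. Let $\lambda^u_n(z)$ and $\lambda^s_n(z)$ be the multipliers of $Df^n$ in these bases, and put $\lambda^*=\lambda_1^*$.

The normal form \cite{KL,KK} is the parametrization $N^u_z:\R\to\F^u(z)$ given by
$$(N_z^u)^{-1}(w)=\int_z^w\prod_{n\geq1}\frac{|\lambda^u(f^{-n}z)|}{|\lambda^u(f^{-n}w')|}\,dw'.$$
It satisfies $f\circ N^u_z(x)=N^u_{fz}(\lambda^u(z)x)$, and two such parametrizations of one leaf differ by an affine map. On bounded intervals the maps $N^u_z$ are uniformly smooth and depend H\"older continuously on $z$. We define $N^s_z$ in the same way. For $*\in\{s,u\}$, put
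$$H^*_{t,z}=(N^*_{\varphi_tz})^{-1}\circ\varphi_t\circ N^*_z .$$
This is a homeomorphism of $\R$ that fixes $0$, depends continuously on $(t,z)$, and satisfies
\begin{equation}\label{equiv}
H^*_{t,f^nz}\big(\lambda^*_n(z)x\big)=\lambda^*_n(\varphi_tz)\,H^*_{t,z}(x).
\end{equation}
For small $x\neq0$, choose $n\in\mathbb Z$ with $|\lambda_n^*(z)x|\asymp1$. Then $|n|=O(\log(1/|x|))$ and $|H^*_{t,z}(x)|\asymp|x\,\lambda_n^*(z)/\lambda_n^*(\varphi_tz)|$ for $|t|\leq 1$. Since $\log|\lambda^*|$ is uniformly continuous, for every $\varepsilon>0$ there is $t_\varepsilon>0$ such that
\begin{equation}\label{holder}
|H^*_{t,z}(x)|\leq|x|^{1-\varepsilon}\qquad\text{for }|t|\leq t_\varepsilon\text{ and all small }x,
\end{equation}
uniformly in $z$. In particular the maps $\varphi_t$, for small $t$, are uniformly H\"older. Define
$$Z^*=\{t\in\R: H^*_{t,z}\text{ is linear for every }z\in M\}.$$
This is a closed subgroup of $\R$. The next lemma is our criterion for membership in it.

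\begin{lemma}\label{zoom}
Let $f$ be transitive. Suppose that there are points $z_k$ and nonzero numbers $r_k,c_k$ such that $H^*_{t,z_k}(r_kx)/c_k\to x$ for every $x\in\R$. Then $t\in Z^*$.
\end{lemma}

\begin{proof}
Choose $n_k\in\mathbb Z$ with $|\lambda^*_{n_k}(z_k)r_k|\asymp1$. Along a subsequence, $f^{n_k}z_k\to z$ and $\lambda^*_{n_k}(z_k)r_k\to a\neq0$. By \eqref{equiv}, $H^*_{t,z}(ax)/H^*_{t,z}(a)=x$. So the set of points $z$ at which $H^*_{t,z}$ is linear is nonempty. It is closed and invariant. It is $*$-saturated because changes of normal form are affine. Lemma \ref{minimal} finishes the proof.
\end{proof}

\section{Temporal distance and smoothness along one strong foliation}

\subsection{The temporal distance}
For $z\in M$ and small $x,y$, let
$$p=N^u_z(x),\qquad q=N^s_z(y),\qquad \{w\}=\F^s_\loc(p)\cap\F^{cu}_\loc(q).$$
There are unique small numbers $G=G_z(x,y)$ and $\Delta=\Delta_z(x,y)$ such that
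$$w=\varphi_\Delta\big(N^u_q(G)\big).$$
The number $\Delta$ is the temporal distance. For small $t$, put $x'=H^u_{t,z}(x)$ and $y'=H^s_{t,z}(y)$. Lemma \ref{asymp} gives
\begin{equation}\label{invar}
\Delta_{\varphi_tz}(x',y')=\Delta_z(x,y),\qquad G_{\varphi_tz}(x',y')=H^u_{t,q}\big(G_z(x,y)\big).
\end{equation}

\begin{lemma}\label{access}
If $\Delta_z(x,y)=0$ for all $z$ and all small $x,y$, then $E^s$ and $E^u$ are jointly integrable and $f$ is not accessible. Otherwise $f$ is accessible.
\end{lemma}

\begin{proof}
In the first case, the surfaces $\bigcup_x\F^s_\loc(N^u_z(x))$ are the plaques of a foliation with $su$-saturated leaves. A leaf meets a center arc in a countable set, so it is not all of $M$.

In the second case, some $\Delta_z$ takes all values in an interval. The points $z$ and $\varphi_\Delta z$ are joined by the $su$-path with vertices $z,p,w,\varphi_\Delta q,\varphi_\Delta z$. The flow permutes accessibility classes, so the stabilizer of the class of $z$ is a subgroup of $\R$ that contains an interval. This class and its complement are therefore saturated by all three foliations. Both are open, so the class is $M$.
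\end{proof}

Until the end of Section \ref{sec:model} we also assume that $f$ is transitive and accessible. Put
$$D(\delta)=\max\{|\Delta_z(x,y)|:z\in M,\ |x|,|y|\leq\delta\}.$$

\begin{lemma}\label{area}
The function $D(\delta)$ is not $o(\delta^2)$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a small smooth disc transverse to $E^c$. The foliations $\F^{cu}$ and $\F^{cs}$ cut $\Sigma$ in two foliations by $C^1$ curves. In suitable coordinates these are almost horizontal and almost vertical.

To an oriented leaf arc from $a$ to $b$, assign the small time $\tau$ for which $\varphi_\tau b$ lies on the corresponding strong plaque of $a$. This number is additive under concatenation. For a rectangle $R$ bounded by four leaf arcs, let $\Delta(R)$ be the sum around $\partial R$. Then $\Delta(R)$ is additive under tilings by rectangles. Up to sign it is a temporal distance based at a corner of $R$, so $|\Delta(R)|\leq D(C\operatorname{diam}R)$.

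Cut $R$ along vertical leaves into thin strips. Cut each strip along horizontal leaves, making each cut at a distance from the previous one equal to the width of the strip there, and let the last piece absorb the remainder. The pieces $R_i$ are as small as we wish, and $(\operatorname{diam}R_i)^2\leq C\operatorname{area}(R_i)$. If $D(\delta)=o(\delta^2)$, summing over the pieces gives $\Delta(R)=0$. Every temporal distance with small $x,y$ has the form $\pm\Delta(R)$, so this contradicts Lemma \ref{access}.
\end{proof}

\subsection{First order expansion}
We use uniformly smooth charts $\chi_z(x,y,\tau)$ with the following properties:
\begin{itemize}
\item $\chi_z(x,0,0)=N^u_z(x)$, $\chi_z(0,y,0)=N^s_z(y)$ and $\chi_z(0,0,\tau)=\varphi_\tau z$;
\item the planes $\{y=0\}$ and $\{x=0\}$ parametrize the $cu$- and $cs$-plaques of $z$;
\item the restriction of $\alpha$ to each of these planes is $d\tau$.
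\end{itemize}
To construct them, parametrize the two plaques by maps $\chi^u(x,\tau)$ and $\chi^s(y,\tau)$ with these axes and with $\tau=\Theta_z$. Then take $\chi^u(x,\tau)+\chi^s(y,\tau)-\varphi_\tau z$ in an ambient chart.

There are functions $A_z,B_z$, vanishing at $0$, such that
$$\alpha=d\tau-A_z(y)\,dx\ \text{ at }(0,y,0),\qquad \alpha=d\tau-B_z(x)\,dy\ \text{ at }(x,0,0).$$
Let $\omega(\delta)$ be the supremum of $|A_z|$ and $|B_z|$ on $[-\delta,\delta]$ over all $z$. Fix $\kappa\in(0,1)$ that is a H\"older exponent for $\alpha$, for the bundles, and for the strong plaques in the $C^2$ topology.

\begin{lemma}\label{expansion}
For $|x|,|y|\leq\delta$,
$$\Delta_z(x,y)=B_z(x)\,y-x\,A_z(y)+O\big(\delta^{1+\kappa}\omega(\delta)+\delta^{2+\kappa}\big).$$
Moreover, $w=N^s_p\big(y+O(\delta^{1+\kappa})\big)$.
\end{lemma}

\begin{proof}
The plaques $\F^s_\loc(p)$ and $\F^u_\loc(q)$ are $O(\delta^\kappa)$-close to the axes in the $C^2$ topology, and they are tangent to $\ker\alpha$. So they have parametrizations
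\begin{align*}
\eta&\mapsto\big(x+O(\delta^\kappa|\eta|),\ \eta,\ B_z(x)\eta+O(\delta^\kappa\eta^2)\big),\\
\xi&\mapsto\big(\xi,\ y+O(\delta^\kappa|\xi|),\ A_z(y)\xi+O(\delta^\kappa\xi^2)\big).
\end{align*}
Their projections to the first two coordinates cross at a point $(x,y)+O(\delta^{1+\kappa})$. Let $w_1\in\F^s_\loc(p)$ and $w_2\in\F^u_\loc(q)$ lie over the crossing. Then $w_1-w_2=(0,0,d)$, where
$$d=B_z(x)y-xA_z(y)+O\big(\delta^{1+\kappa}\omega(\delta)+\delta^{2+\kappa}\big).$$
The short unstable, center, stable path from $w_2$ to $w_1$ has corners $N^u_q(G)$ and $w$, and length $O(|d|)$. The integral of $\alpha$ along it is $\Delta$, and the integral of $d\tau$ is $d$. Since $\alpha-d\tau=O(\delta^\kappa)$ on this path, $\Delta=d\,(1+O(\delta^\kappa))$. This proves the first assertion.

The second follows because $w$ is within $O(|d|)=O(\delta^{1+\kappa})$ of $w_1$, and the normal form coordinate on $\F^s_\loc(p)$ is $\eta\,(1+O(\delta^\kappa))$ for $\eta=O(\delta)$.
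\end{proof}

The two main terms could cancel. The next lemma gives scales at which their difference dominates the error. Define
$$\sigma=\sup\{r\leq1:\omega(\delta)=O(\delta^r)\}\in[\kappa,1].$$

\begin{lemma}\label{lower}
For every $\varepsilon>0$ there are arbitrarily small $\delta$ with $D(\delta)\geq\delta^{1+\sigma+\varepsilon}$.
\end{lemma}

\begin{proof}
If $\sigma=1$, use Lemma \ref{area}. Suppose that $\sigma<1$ and that the conclusion fails. Add the expansions at $(\delta,\delta)$ and $(\delta,-\delta)$ and divide by $\delta$. This gives
$$A_z(\delta)+A_z(-\delta)=O(\delta^{\sigma'})$$
for some $\sigma'\in(\sigma,1)$.

Let $Y$ be a smooth vector field on $M$, with components $Y^x,Y^y,Y^\tau$ in the chart $\chi_z$. On the $y$-axis, $\alpha(Y)=Y^\tau-A_zY^x$. The symmetric second difference of this function at $0$, with step $\delta$, is therefore $O(\delta^{\sigma'})$. Changes of normal form are affine, with bounded slope for nearby points. So the same bound holds at every point of a stable plaque. By (F5), $\alpha(Y)$ is uniformly $\sigma'$-H\"older along stable leaves. The same argument applies along unstable leaves. Hence $\omega(\delta)=O(\delta^{\sigma'})$, which contradicts the definition of $\sigma$.
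\end{proof}

\subsection{Comparison of five times}

\begin{proposition}\label{one}
We have $Z^u=\R$ or $Z^s=\R$.
\end{proposition}

\begin{proof}
Suppose that both groups are discrete. Let $\varepsilon=\kappa/6$. Choose distinct times $t_1,\dots,t_5\in[0,t_\varepsilon]$, so small that no difference $t_j-t_i$ with $i\neq j$ lies in $Z^u\cup Z^s$.

\smallskip
\noindent\textbf{Step 1:} \textit{Rescaling.}
By Lemma \ref{lower} there are $\delta_k\to0$, $z_k\in M$ and $x_k,y_k\in[-1,1]$ with
$$|\Delta_{z_k}(\delta_kx_k,\delta_ky_k)|=D(\delta_k)\geq\delta_k^{1+\sigma+\varepsilon}.$$
For $x,y\in[-1,1]$, put
$$F_k(x,y)=\frac{\Delta_{z_k}(\delta_kx,\delta_ky)}{D(\delta_k)},\quad
u_{k,i}(x)=\frac{H^u_{t_i,z_k}(\delta_kx)}{H^u_{t_i,z_k}(\delta_k)},\quad
v_{k,i}(y)=\frac{H^s_{t_i,z_k}(\delta_ky)}{H^s_{t_i,z_k}(\delta_k)}.$$
Argue as in Lemma \ref{zoom}. Along a subsequence there are $z^+\in M$ and $a\neq0$, independent of $i$, such that $u_{k,i}$ converges uniformly to
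$$u_i(x)=H^u_{t_i,z^+}(ax)/H^u_{t_i,z^+}(a).$$
In the same way $v_{k,i}\to v_i$. These limits are strictly increasing and take the value $1$ at $1$.

Now use \eqref{invar} and \eqref{holder}, and apply Lemma \ref{expansion} at $\varphi_{t_i}z_k$ with $\delta=\delta_k^{1-\varepsilon}$. The error term is
$$O\big(\delta_k^{(1-\varepsilon)(1+\kappa+\sigma-\varepsilon)}\big)=O\big(\delta_k^{1+\sigma+2\varepsilon}\big)=o(D(\delta_k)).$$
So for each $i$ there are functions $a_{k,i},b_{k,i}$ such that, uniformly,
$$F_k(x,y)=u_{k,i}(x)a_{k,i}(y)+b_{k,i}(x)v_{k,i}(y)+o(1).$$
Eliminating these two functions gives
\begin{equation}\label{tensor}
F_k(x,y)-u_{k,i}(x)F_k(1,y)-F_k(x,1)v_{k,i}(y)+u_{k,i}(x)F_k(1,1)v_{k,i}(y)=o(1).
\end{equation}

\smallskip
\noindent\textbf{Step 2:} \textit{Any three of the $u_i$ are linearly independent, and so are any three of the $v_i$.}
The coefficients of a linear relation sum to zero, as one sees by evaluating at $1$. So a nontrivial relation can be written as $u_i=cu_j+c'u_l$, with distinct indices, $c>0$ and $c'\geq0$. The functions are increasing, so $u_j\circ u_i^{-1}$ is Lipschitz with constant $1/c$.

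Up to linear changes of variable, this map is the restriction of $H^u_{t_j-t_i,\varphi_{t_i}z^+}$ to an interval. It is Lipschitz and nonconstant, so it has a nonzero derivative at some point. Take that point as base point. Lemma \ref{zoom} then gives $t_j-t_i\in Z^u$, contrary to the choice of the times. The proof for the $v_i$ is the same.

\smallskip
\noindent\textbf{Step 3:} \textit{Conclusion.}
Choose finite sets $\mathcal X,\mathcal Y\subset[-1,1]$, containing $1$, on which the independence of Step 2 already holds. Add to $\mathcal X$ one more index, at which the $k$-th functions are evaluated at $x_k$. Add to $\mathcal Y$ an index for $y_k$ in the same way.

Along a subsequence, the values of $F_k$ converge to a matrix $F$. It is nonzero because $|F_k(x_k,y_k)|=1$. The values of $u_{k,i}$ and $v_{k,i}$ converge to vectors, which we still call $u_i$ and $v_i$. By \eqref{tensor},
$$F=u_i\otimes a_i+b_i\otimes v_i\qquad(i=1,\dots,5)$$
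for some vectors $a_i,b_i$. Thus the column space $U$ and the row space $V$ of $F$ have dimension at most two.

For each $i$ we have $u_i\in U$ or $v_i\in V$. Otherwise the tensor product of the quotient maps by $u_i$ and by $v_i$ would be injective on $U\otimes V$, although it sends $F$ to zero. So three of the $u_i$ lie in $U$, or three of the $v_i$ lie in $V$. This contradicts Step 2.
\end{proof}

\section{The other strong foliation}

In this section we assume that $Z^u=\R$, and we write $H^u_{t,z}(x)=c(t,z)x$. Define
$$\Phi_z(x,\tau)=\varphi_\tau\big(N^u_z(x)\big)=N^u_{\varphi_\tau z}\big(c(\tau,z)x\big).$$
The first expression is uniformly smooth in $\tau$ and the second is uniformly smooth in $x$. By (F3), $\Phi_z$ is a uniformly smooth parametrization of $\F^{cu}_\loc(z)$. In particular,
\begin{equation}\label{Xcu}
X\text{ is uniformly smooth along $cu$-leaves.}
\end{equation}
The maps $\Phi_z$ depend H\"older continuously on $z$ in the $C^0$ topology, and by interpolation in the $C^1$ topology. We now choose the charts so that $\chi_z(x,0,\tau)=\Phi_z(x,\tau)$. We decrease $\kappa$ when necessary.

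\begin{proposition}\label{two}
If $Z^u=\R$, then $Z^s=\R$ or $E^s$ is smooth.
\end{proposition}

The idea is that the non-smooth part of a short stable holonomy is proportional to the length of the holonomy. If this part is not zero, it measures stable lengths in a way that the flow must respect.

\begin{proof}
Fix a small $e>0$. Let $|x|\leq2e$, let $y\neq0$ be small, and let $p,q,w$ be as in the definition of $\Delta_z(x,y)$. Put
$$j_z(x)=\prod_{n\geq1}\frac{\lambda^s(f^{-n}p)}{\lambda^s(f^{-n}z)}.$$
Let $V_z(x)\in\R^3$ be the vector $j_z(x)\,(N^s_p)'(0)$, written in the chart $\chi_z$. It spans $E^s(p)$, it is continuous in $x$, and $|V_z(x)|\asymp1$.

\smallskip
\noindent\textbf{Step 1:} \textit{In the chart $\chi_z$,}
\begin{equation}\label{w}
w=(x,0,0)+yV_z(x)+O(|y|^{1+\kappa}).
\end{equation}
Write $w=N^s_p(\tilde y)$. The image of the quadrilateral under $f^{-n}$ has parameters
$$x_n=\lambda^u_{-n}(z)x,\qquad y_n=\lambda^s_{-n}(z)y,\qquad \tilde y_n=\lambda^s_{-n}(p)\tilde y.$$
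Let $n$ be the first time at which $|y_n|\geq|\lambda^u_{-n}(z)|$. Then $n\asymp\log(1/|y|)$ and $|x_n|\leq|y_n|$, and $|y_n|$ is bounded by a positive power of $|y|$. All the intermediate quadrilaterals are small. The second assertion of Lemma \ref{expansion} gives $\tilde y_n=y_n(1+O(|y_n|^\kappa))$. The ratio $\lambda^s_{-n}(z)/\lambda^s_{-n}(p)$ converges to $j_z(x)$ exponentially fast. Hence $\tilde y=j_z(x)y+O(|y|^{1+\kappa})$ for a smaller $\kappa$, and \eqref{w} follows.

\smallskip
\noindent\textbf{Step 2:} \textit{Finite differences of the holonomy.}
Put
$$h_{z,y}(x)=\big(G_z(x,y),\,0,\,\Delta_z(x,y)\big),\qquad \Psi(\xi,\eta,\tau)=\chi_z^{-1}\Phi_q(\xi,\tau)+(0,\eta,0).$$
The map $\Psi$ depends on $z$ and $y$ but not on $x$. It is uniformly smooth and $O(|y|^\kappa)$-close to the identity in the $C^1$ topology. By definition $w=\Psi(h_{z,y}(x))$. Applying $\Psi^{-1}$ to \eqref{w} gives
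$$h_{z,y}(x)=\Psi^{-1}(x,0,0)+yV_z(x)+O(|y|^{1+\kappa}).$$
The first term is uniformly smooth in $x$. So for each fixed $K$, whenever $[x,x+K\rho]\subset[-2e,2e]$,
\begin{equation}\label{diff}
\nabla^K_\rho h_{z,y}(x)=y\,\nabla^K_\rho V_z(x)+O\big(\rho^K+|y|^{1+\kappa}\big).
\end{equation}

\smallskip
\noindent\textbf{Step 3:} \textit{The alternative.}
Suppose first that the functions $V_z$ are uniformly smooth on $[-e/2,e/2]$. Then $E^s$ is uniformly smooth along unstable leaves. It is uniformly smooth along $cs$-leaves by (F2). By (F3) it is smooth.

Otherwise the $V_z$ are not uniformly $C^r$ on that interval, for some non-integer $r>0$. Choose $L>2r/\kappa$ and an integer $K>L+1+r$. By (F5) there are $z_k$, $x_k$ and $\rho_k\to0$, with $[x_k,x_k+K\rho_k]\subset[-e,e]$, such that the vectors
$$W_k=\nabla^K_{\rho_k}V_{z_k}(x_k)\quad\text{satisfy}\quad|W_k|\geq\rho_k^r.$$
Choose $\varepsilon>0$ with $(1-\varepsilon)(1+\kappa)\geq1+\kappa/2$. Fix $t$ so small that $|t|\leq t_\varepsilon$ and $1/2\leq c(t,\cdot)\leq2$. Put
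$$z_k'=\varphi_tz_k,\qquad c_k=c(t,z_k),\qquad W_k'=\nabla^K_{c_k\rho_k}V_{z_k'}(c_kx_k).$$

Let $\rho_k^{L+1}\leq|y|\leq\rho_k^L$, and put $y'=H^s_{t,z_k}(y)$ and $q=N^s_{z_k}(y)$. Since $H^u$ is linear, \eqref{invar} reads
$$h_{z_k',y'}(c_kx)=\operatorname{diag}\big(c(t,q),1,1\big)\,h_{z_k,y}(x).$$
Here $c(t,q)=c_k+o(1)$ does not depend on $x$. Take $K$-th differences and apply \eqref{diff} to both sides. By \eqref{holder} and the choice of $L$ and $K$, all the errors are
$$O\big(\rho_k^K+|y|^{1+\kappa/2}\big)=o(|y|\rho_k^r).$$
With $\Lambda_k=\operatorname{diag}(c_k,1,1)$, we obtain
$$y'\,W_k'=y\,\big(\Lambda_kW_k+o(|W_k|)\big),$$
uniformly for $y$ in the given range. Take the scalar product with $\Lambda_kW_k$. This gives $y'=b_ky\,(1+o(1))$, where $b_k\neq0$ does not depend on $y$.

For $r_k=\rho_k^{L+1/2}$ it follows that $H^s_{t,z_k}(r_ky)/(b_kr_k)\to y$ for every $y\in\R$. By Lemma \ref{zoom}, $t\in Z^s$. This holds for all small $t$, so $Z^s=\R$.
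\end{proof}

\section{Building the contact model}\label{sec:model}

\begin{proposition}\label{model}
If $Z^u=\R$ and $E^s$ is smooth, then $f$ is smoothly conjugate to a stable slide of a contact model.
\end{proposition}

We keep the transverse smooth structure of $\F^s$ and change the smooth structure along its leaves. Near $z$, project along stable plaques to $\F^{cu}_\loc(z)$ and apply $\Phi_z^{-1}$. This defines a smooth submersion $\Pi_z=(x,\tau)$ with $\Pi_z\circ\varphi_t=\Pi_z+(0,t)$. Therefore
$$\alpha=d\tau-P\,dx$$
for a continuous function $P=P_z$, which vanishes on $\F^{cu}_\loc(z)$.

Unstable plaques project to graphs $\tau=u(x)$ of uniformly smooth functions, and $P=u'(x)$ along them. Put $Q=u''(x)$. Both $P$ and $Q$ are continuous and constant along the flow.

The transition maps between these submersions, and the maps induced by $f$, are smooth and commute with translations in $\tau$. So they have the form $(x,\tau)\mapsto(a(x),\tau+b(x))$, and they transform $P$ and $Q$ by
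\begin{equation}\label{jets}
\tilde P=\frac{P+b'}{a'},\qquad \tilde Q=\frac{Q+b''-\tilde P\,a''}{(a')^2}.
\end{equation}
From $\Pi_z$ to $\Pi_{fz}$, the map $f$ induces $(x,\tau)\mapsto(\lambda^u(z)x,\tau)$.

\begin{lemma}\label{monotone}
The function $P$ is strictly monotone on every stable plaque.
\end{lemma}

\begin{proof}
Put $T_z(y)=P_z(N^s_z(y))$ for small $y$. By \eqref{jets},
\begin{equation}\label{T}
T_{f^nz}\big(\lambda^s_n(z)y\big)=T_z(y)/\lambda^u_n(z).
\end{equation}
This relation extends $T_z$ to $\R$, continuously in $(z,y)$. If $z'\in\F^s(z)$, then $T_{z'}$ and $T_z$ differ by affine changes of the source and the target. Their slopes are $\asymp1$ when the stable distance from $z$ to $z'$ is bounded.

We first show that $T_z$ has uniformly bounded variation on bounded intervals. Let $J$ be a stable arc through $z$ of small fixed length $e$. For large $n$, cut $f^{-n}J$ into arcs $J_i$ of length between $e$ and $2e$, with midpoints $z_i$. By \eqref{T}, the oscillation of $P_z$ on $f^nJ_i$ is $O(1/|\lambda^u_n(z_i)|)$.

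The sets
$$S_i=\bigcup_{z'\in f^nJ_i}\Phi_{z'}\big([-e,e]^2\big)$$
have disjoint interiors. By bounded distortion and the boundedness of $c(\tau,\cdot)$, the set $f^{-n}S_i$ contains an unstable arc of length $\asymp1/|\lambda^u_n(z_i)|$ centered at each point of $\bigcup_{|\tau|\leq e}\varphi_\tau J_i$. This last set contains a $cs$-disc of fixed radius. By transversality, $f^{-n}S_i$ contains a neighborhood of thickness $\asymp1/|\lambda^u_n(z_i)|$ of a smaller disc. Comparing volumes gives
$$\sum_i\frac1{|\lambda^u_n(z_i)|}\leq C\operatorname{vol}(M).$$
The mesh of the partition $\{f^nJ_i\}$ tends to zero and $P_z$ is continuous. So its variation on $J$ is uniformly bounded.

Next we find a point at which $T$ is monotone on $\R$. If $T_z$ is constant, $z$ is such a point. Otherwise apply the differentiation theorem to the signed measure $dT_z$ with respect to its total variation. After moving $z$ along its leaf, one of the positive and negative variations of $T_z$ on $[-r,r]$ is $o(1)$ times the total variation, as $r\to0$. By \eqref{T} and the uniform bound just proved, one of the two variations of $T_{f^{-n}z}$ on any fixed interval tends to zero. So $T$ is monotone at every accumulation point of $(f^{-n}z)$.

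The set of $z$ for which $T_z$ is monotone is closed, invariant and $s$-saturated. By Lemma \ref{minimal} it is $M$. If some $T_z$ were constant on an interval, the same argument would show that every $T_z$ vanishes. Then $\alpha=d\tau$ locally, which contradicts accessibility.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
\textbf{Step 1:} \textit{A new smooth structure.}
By Lemma \ref{monotone} and invariance of domain, the maps $(x,\tau,P)$ are local homeomorphisms to $\R^3$. By \eqref{jets} they form a smooth atlas. Let $M_0$ be the space $M$ with this atlas, and let $f_0$ be the map $f$ regarded as a map of $M_0$.

By \eqref{jets}, $f_0$ is a smooth diffeomorphism that preserves the smooth contact form $d\tau-P\,dx$. It also preserves the line fields spanned by
$$\partial_P,\qquad\partial_\tau,\qquad\partial_x+P\partial_\tau+Q\partial_P.$$
In the charts centered at $z$ and $fz$, the corresponding multipliers are $1/\lambda^u(z)$, $1$ and $\lambda^u(z)$. So $f_0$ is partially hyperbolic. It has the same strong leaves as $f$, and so it is accessible. It preserves the contact volume and has one-dimensional center, so it is ergodic by \cite{BW}.

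\smallskip
\noindent\textbf{Step 2:} \textit{The map $f_0$ is a contact model.}
We must show that $Q$ is smooth on $M_0$. Here we follow the idea of Ghys \cite{Gh} of viewing the unstable leaves as solutions of the equation $u''=Q$; compare also \cite{HK}. On a stable plaque, consider the ratio
$$\frac{Q(P+\rho)+Q(P-\rho)-2Q(P)}{\rho^2}.$$
By \eqref{jets}, it is unchanged by transition maps and by $f_0$. Iterating backwards until $\rho$ has a fixed size shows that it is bounded. Hence $Q$ has a Lipschitz derivative on each stable plaque.

So $\partial_P^2Q$ exists almost everywhere and defines an $f_0$-invariant function on $M_0$. By ergodicity it is constant. Thus $Q$ is a polynomial of degree at most two in $P$ on almost every stable plaque, and by continuity on every one. Since $Q$ does not depend on $\tau$, it is uniformly smooth along $cs$-leaves. Along unstable leaves it equals $u''(x)$, which is uniformly smooth. By (F3), $Q$ is smooth.

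\smallskip
\noindent\textbf{Step 3:} \textit{Smoothing the identity map $M\to M_0$.}
By \eqref{jets}, the coordinate $P$ defines an affine structure on the stable leaves. We can therefore take barycenters inside stable plaques. Approximate $P$ in each chart by a function that is smooth on $M$, and combine the approximations using barycenters and a partition of unity. This gives smooth maps $h_1:M\to M_0$, arbitrarily $C^0$-close to the identity, that move each point within its stable plaque.

Let $\gamma_z$ be a unit speed parametrization of $\F^s(z)$ in $M$, with $\gamma_z(0)=z$. Fix an even smooth probability density $\beta$ supported near $0$. Let $h(z)$ be the barycenter of the points $h_1(\gamma_z(r))$ with weight $\beta(r)\,dr$. Then $h:M\to M_0$ is smooth and preserves the coordinates $(x,\tau)$. The derivative of $P\circ h$ along $\gamma_z$ at $z$ is
$$-\int P\big(h_1(\gamma_z(r))\big)\,\beta'(r)\,dr.$$
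If $h_1$ is replaced by the identity, this equals $\int\beta\,d(P\circ\gamma_z)$, which is nonzero by Lemma \ref{monotone}. By compactness it is nonzero everywhere once $h_1$ is close enough to the identity.

So $h$ is a local diffeomorphism homotopic to a homeomorphism, and hence a diffeomorphism. Both $h$ and $h^{-1}$ move points a bounded distance along stable leaves. Therefore $h\circ f\circ h^{-1}$ is a stable slide of $f_0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\noindent\textit{\textbf{Part 1: The dichotomy.}}
By Proposition \ref{one}, after replacing $f$ by $f^{-1}$ if necessary, we have $Z^u=\R$. If $Z^s\neq\R$, Propositions \ref{two} and \ref{model} give alternative (2). If $Z^s=\R$, then \eqref{Xcu}, applied to $f$ and to $f^{-1}$, shows that $X$ is uniformly smooth along $\F^{cu}$ and along $\F^s$. By (F3), $X$ is smooth, and so is the flow.

To describe a smooth center flow we use \cite[Theorem C]{BZ}. It says that a transitive $f$ with neutral center is, up to finite lifts and iterates, topologically conjugate to a rotation extension of an Anosov automorphism of $\T^2$ or to the time-one map of a topological Anosov flow. These lifts and iterates are again transitive \cite{BZ}. Short center arcs stay short under all iterates. By expansivity, the conjugacy therefore sends center leaves to fibers in the first case and to flow lines in the second.

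In the first case every orbit of $(\varphi_t)$ is closed. Let $z$ have period $\ell$. Then $|c(\ell,z)|=1$, since otherwise the orbits of nearby points of $\F^u(z)$ would accumulate on the orbit of $z$. So $\varphi_{2\ell}$ is the identity on $\F^u(z)$ and on all its iterates. By Lemma \ref{minimal}, $\varphi_{2\ell}=\id$.

In the second case, on the finite cover, $f^k(z)=\varphi_{T(z)}(z)$ for some $k\geq1$ and a continuous function $T$. This function is invariant, and so it is constant. Thus $f^k=\varphi_T$ on $M$. This map is partially hyperbolic with center $\R X$, so $T\neq0$ and the flow is Anosov.

\medskip
\noindent\textit{\textbf{Part 2: Slides have center flows.}}
Let $f_0$ be a contact model with contact form $\alpha_0$. It is accessible by Chow's theorem. It preserves a volume, so it is ergodic by \cite{BW}, and hence transitive. The smooth section $X_0$ of its center bundle with $\alpha_0(X_0)=1$ generates a center flow of $f_0$.

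Let $g$ be a stable slide of $f_0$. Since $f_0$ contracts stable leaves, the stable distance between $g^nz$ and $f_0^nz$ is bounded for $n\geq0$. On $TM/E^s$, the map $Dg^n$ is therefore $Df_0^n$ followed by the linear holonomy of the smooth foliation $\F^s$ along an arc of bounded length. This holonomy preserves $X_0$ modulo $E^s$, because the flow of $X_0$ preserves $\F^s$.

So $Dg$ contracts $E^s$, fixes $X_0$ modulo $E^s$, and expands $TM/(E^s\oplus\R X_0)$. It follows that $g$ is partially hyperbolic, and that its center bundle is spanned by a continuous invariant vector field $X$. By \cite[Theorem 7.5]{HHU}, a neutral center bundle is uniquely integrable and the map is dynamically coherent. Thus $X$ generates a center flow of $g$.

Both $f_0$ and $g$ contract the stable leaves. So the limits
$$k=\lim_{n\to\infty}f_0^n\circ g^{-n},\qquad k'=\lim_{n\to\infty}g^n\circ f_0^{-n}$$
exist uniformly, and they move points a bounded distance along these leaves. They satisfy $k\circ g=f_0\circ k$ and $k'\circ f_0=g\circ k'$. The map $k'\circ k$ commutes with $g$ and has bounded displacement along leaves that $g^{-1}$ expands, so it is the identity. Similarly $k\circ k'=\id$. Hence $g$ is topologically conjugate to $f_0$, and in particular it is transitive. By Lemma \ref{asymp} the conjugacy respects both strong foliations, so $g$ is accessible. Unstable slides are treated by taking inverses.

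\medskip
\noindent\textit{\textbf{Part 3: Slides with no $C^1$ center flow.}}
Let $f_0$ be a contact model with a center circle $\mathcal C$ consisting of fixed points. One example is a partially hyperbolic Heisenberg automorphism that acts trivially on the center of the group. Another is the time-one map of the geodesic flow of a hyperbolic surface with a closed geodesic of length one.

Let $Y$ be a smooth vector field spanning $E^s$ near a point $z_0\in\mathcal C$. Let $\psi$ be a $C^\infty$-small function, supported near $z_0$, with $\psi=0$ on $\mathcal C$ and $Y\psi(z_0)\neq0$. Let $S$ be the time-one map of $\psi Y$. Then $g=S\circ f_0$ is a stable slide of $f_0$.

The circle $\mathcal C$ consists of fixed points of $g$, so it is a center leaf of $g$. The stable eigenvalue of $Df_0$ is constant along $\mathcal C$. That of $Dg$ differs from it by the factor $e^{Y\psi(z_0)}\neq1$ at $z_0$, and agrees with it outside the support of $\psi$. A $C^1$ center flow would conjugate the derivatives of $g$ at any two points of $\mathcal C$. So $g$ has no $C^1$ center flow. This completes the proof of Theorem \ref{main}. \qed

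\subsection{Proof of Corollary \ref{skew}}
Let $\mu$ be an ergodic m.m.e.\ with zero center exponent. We recall the construction of a center flow from \cite{HHTU,TC}. The circle fibers carry no entropy. So $\mu$ projects to the m.m.e.\ of the quotient map, which has full support and local product structure. By the invariance principle \cite[Theorem D]{AV}, $\mu$ has a continuous family of conditional probabilities on the center leaves that is invariant under stable and unstable holonomies. By continuity the family is also $f$-invariant.

The union of the supports of these probabilities is closed, invariant and $su$-saturated. For each $a>0$, so is the set of atoms of mass at least $a$. Under either hypothesis of the corollary, such a set is empty or equal to $M$. Hence the conditional measures have full support and no atoms.

For $t\in[0,1)$, let $\varphi_tz$ be the point of $\F^c(z)$ such that the positive arc from $z$ to $\varphi_tz$ has measure $t$. This defines a center flow that is a free action of $\R/\mathbb Z$. The measure $\mu$ is ergodic and has full support, so $f$ is transitive.

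If $f$ is not accessible, Lemma \ref{access} gives (2). Otherwise Theorem \ref{main} applies. Either the action is smooth, which is (3), or $f$ is smoothly conjugate to a slide. By Part 2, the model is then topologically conjugate to $f$. So its center leaves are compact and it is of Heisenberg type, which is (4).

The torus $\T^3$ is not finitely covered by a Heisenberg nilmanifold. For accessible $f$ on $\T^3$ with a non-hyperbolic ergodic m.m.e., only (3) remains. The quotient by the action is then a smooth $2$-torus, on which $f$ induces a smooth Anosov diffeomorphism. A principal circle bundle over $\T^2$ with total space $\T^3$ is trivial, and this gives the stated form. Conversely, every invariant measure of a map of that form has zero center exponent. \qed

\subsection{Proof of Corollary \ref{flows}}
By \cite[Theorem F]{CP}, under these hypotheses $f$ is the time-one map of a topological Anosov flow whose orbits are the center leaves. This flow is a center flow. Minimality of the strong foliations implies that $f$ is transitive. So Theorem \ref{main} gives the first assertion.

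For the second, take the examples of Part 3 near the time-one map of the geodesic flow. They are discretized Anosov flows, being small perturbations of that map. By Part 2 they are conjugate to it by a homeomorphism that respects the strong foliations. So they are accessible and their strong foliations are minimal. All their center exponents vanish, and they have no $C^1$ center flow. \qed

\end{document}
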